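\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\C}{\mathbb C}
\newcommand{\RX}{\mathcal R(X)}
\newcommand{\cL}{\mathcal L}
\newcommand{\bq}{\mathbf q}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Similarity classes and rational dilation]{Similarity classes and the failure of rational dilation on multiply connected domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{47A25 (Primary), 30F10, 47A20, 47A45 (Secondary)}
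\keywords{spectral sets, dilations, similarity, multiply connected domains, inner functions, hyperelliptic surfaces}

\begin{abstract}
Let $R$ be a bounded plane domain whose boundary $B$ consists of finitely many, and at least three, disjoint Jordan curves. We determine all similarity classes of Hilbert space operators in which rational dilation on $R$ fails. An operator having $\overline R$ as a spectral set is similar to one which has $\overline R$ as a spectral set and has no normal $B$-dilation, except in three cases. After a singular normal summand is removed, these are the quadratic operators and, when $R$ is conformally a sphere with collinear slits, the $3\times3$ matrices and an explicit family of rank two perturbations of scalars. In the three exceptional cases a dilation always exists.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $R\subset\C$ is a bounded domain whose boundary $B$ is the union of disjoint Jordan curves $B_0,\dots,B_g$, with $g\ge2$. Put $X=R\cup B$, and let $\RX$ be the algebra of rational functions with poles off $X$, with the supremum norm.

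The set $X$ is a \emph{spectral set} for an operator $T$ on a Hilbert space $H$ when $\sigma(T)\subset X$ and $\|f(T)\|\le\|f\|$ for all $f\in\RX$. We say that $T$ \emph{dilates}, or has a normal $B$-dilation, when there is a normal operator $N$ on a larger space with $\sigma(N)\subset B$ and
\[
 f(T)=P_Hf(N)|_H,\qquad f\in\RX .
\]
By a \emph{counterexample} we mean an operator which has $X$ as a spectral set and does not dilate.

There are no counterexamples on the disk, by the Sz.-Nagy dilation theorem, and none on an annulus, by a theorem of Agler \cite{Ag}. Dritschel and McCullough \cite{DM} proved that one exists on every triply connected domain. Their operator comes from a separation argument. It can be taken to be a matrix, but its size and spectrum are not controlled. Agler, Harland and Raphael \cite{AHR} found a $4\times4$ counterexample on a particular triply connected domain with the help of a computer. Pickering \cite{Pi} extended the theorem of \cite{DM} to symmetric domains of higher connectivity, and Ball and Guerra Huam\'an \cite{BG} studied the convexity theory behind these examples. In the other direction, no $2\times2$ matrix is a counterexample, and neither is any operator satisfying a quadratic equation; see Misra \cite{Mi}, Nakazi and Takahashi \cite{NT}, and Bhattacharyya and Misra \cite{BM}.

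Our purpose is to describe, up to similarity, all of the counterexamples. Some terminology is needed. As in \cite{Pi}, call $R$ \emph{symmetric} if there is a conformal map $\zeta$ of $R$ onto $\wh\C\setminus\Lambda$, where $\Lambda\subset\mathbb R$ is a union of $g+1$ disjoint compact intervals. Every triply connected domain is symmetric. Two points $b,c$ of a symmetric domain, possibly equal, are \emph{paired} if $\zeta(c)=\overline{\zeta(b)}$, or if $\zeta(b)$ and $\zeta(c)$ lie in the same component of $(\mathbb R\cup\{\infty\})\setminus\Lambda$. This does not depend on $\zeta$, which is unique up to a real M\"obius map.

\begin{definition}
An operator $A$ with $\sigma(A)\subset R$ is \emph{exceptional} if at least one of the following holds.
\begin{enumerate}
\item[(E1)] $A$ satisfies a polynomial equation of degree two.
\item[(E2)] $R$ is symmetric and $A$ acts on a space of dimension three.
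\item[(E3)] $R$ is symmetric, $A-a$ has rank two for some $a\in R$, and the two eigenvalues of $A$ on the range of $A-a$ are paired.
\end{enumerate}
A normal operator is \emph{singular} if its spectrum lies in $B$ and its scalar spectral measures are singular with respect to harmonic measure.
\end{definition}

Our main result is as follows.

\begin{theorem}\label{thm:main}
Suppose $X$ is a spectral set for the operator $A$. The following are equivalent.
\begin{enumerate}
\item Every operator which is similar to $A$ and has $X$ as a spectral set has a normal $B$-dilation.
\item $A$ is the orthogonal direct sum of a singular normal operator and an exceptional operator, either of which may be absent.
\end{enumerate}
\end{theorem}

By a theorem of Herrero and Voiculescu (see \cite[Chapter 9]{Pa}), any operator with spectrum in $R$ is similar to one having $X$ as a spectral set. Also, an exceptional operator has a minimal polynomial of degree at most three, and the direct sum of two copies of a cyclic $3\times3$ matrix is not exceptional. We therefore have the following consequences.

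\begin{corollary}
\begin{enumerate}
\item An operator with spectrum in $R$ is similar to a counterexample if and only if it is not exceptional. In particular, any four points of $R$, distinct or not, are the eigenvalues of a $4\times4$ counterexample.
\item A polynomial with all its zeros in $R$ annihilates some counterexample if and only if its degree is at least three.
\item A normal operator with spectrum in $B$ is similar to a counterexample if and only if it is not singular.
\end{enumerate}
\end{corollary}

A conformal map of $R$ onto a domain bounded by circles extends to a homeomorphism of the closures. By Mergelyan's theorem it identifies the uniform closures of the two algebras of rational functions, and so it preserves all the notions above. From now on, then, $B_0$ is the unit circle and $B_1,\dots,B_g$ are circles inside it with centers $z_1,\dots,z_g$.

The proof rests on one construction. From a matrix $S$ and a Hermitian form $\Gamma$ we build a matrix $T$, larger by two dimensions and of prescribed Jordan form, for which
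\begin{equation}\label{eq:split}
 \ip{f(T)\xi}{\eta}=\int_B f\,u_\xi\overline{u_\eta}\,\omega+\Gamma(f(S)k_\xi,k_\eta),\qquad f\in\RX .
\end{equation}
Here $\omega$ is a positive measure and $u_\xi$, $k_\xi$ depend linearly on $\xi$. A Schur complement argument shows that $T$ dilates exactly when $S$ does. The scalar inequalities behave differently, since the first term can compensate for a small failure of the second. Whether it does so depends on the dimension of a space of meromorphic functions on the double of $R$. When that space is small we obtain a counterexample. When it is as large as possible, the construction can be run backwards to produce a dilation.

Section~2 collects the function theory, and Section~3 contains the construction. Four kinds of small counterexample are produced in Section~4, and the exceptional operators are dilated in Section~5. In the last section we pass from matrices to arbitrary operators, using \eqref{eq:split} once more to deal with singular inner functions.

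\section{Spectral Sets and Function Theory on the Double}

We use the Hardy space theory of $R$ as found in \cite{Fi}, and the theory of compact Riemann surfaces as found in \cite{FK}.

\subsection{Dilations and intertwiners}
Arveson's theorem \cite{Ar} states that $T$, with $\sigma(T)\subset X$, dilates if and only if $\|F(T)\|\le\|F\|$ for every square matrix $F$ with entries in $\RX$.

Hermitian forms are linear in the first variable, and $\Gamma(k)$ means $\Gamma(k,k)$. Given an operator $S$ and a Hermitian form $\Gamma$ on the same space, we say that $(S,\Gamma)$ \emph{dilates} if there are measures $\mu_{k,l}$ on $B$, sesquilinear in $(k,l)$, with $\mu_{k,k}\ge0$ and
\[
 \Gamma(f(S)k,l)=\int_Bf\,d\mu_{k,l},\qquad f\in\RX .
\]
This forces $\Gamma\ge0$. When $\Gamma$ is the inner product it is equivalent, by Naimark's theorem, to $S$ having a normal $B$-dilation. For a fixed matrix $S$, the forms with this property make up a closed convex cone.

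Call an operator \emph{obstructed} if it is similar to a counterexample.

\begin{lemma}\label{lem:intertwine}
Suppose $X$ is a spectral set for $A$, and $T$ is obstructed. If $WA=TW$ for a bounded $W$ with dense range, or $AV=VT$ for a bounded injective $V$, then $A$ is obstructed.
\end{lemma}

\begin{proof}
We may take $T$ to be a counterexample. In the first case, $X$ is a spectral set for $A$ in each of the equivalent Hilbert norms $(\|W\xi\|^2+\delta\|\xi\|^2)^{1/2}$, $\delta>0$. There are a matrix function $F$ and a column of vectors $\eta$ with $\|F(T)\eta\|>\|F\|\,\|\eta\|$, and the entries of $\eta$ can be chosen in the range of $W$. Hence $\|F(A)\|>\|F\|$ in the new norm when $\delta$ is small.

For the second case use transposes: $A^t=CA^*C$, where $C$ is a conjugation. Since $\|F(A^t)\|=\|F^t(A)\|$, transposition preserves both the spectral set property and the existence of a dilation. Now $V^tA^t=T^tV^t$ and $V^t$ has dense range, so the first case applies.
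\end{proof}

\subsection{Minimal inner functions}
Let $Y$ be the double of $R$. It has genus $g$, and an anticonformal involution $J$ whose fixed set is $B$. For $u$ meromorphic on $Y$ put $u^\#=\overline{u\circ J}$, so that $u^\#=\bar u$ on $B$. For a divisor $N$ put
\[
 \wh N=N+JN,\qquad L(N)=\{u:(u)\ge-N\},\qquad \ell(N)=\dim L(N).
\]
Linear equivalence is denoted by $\sim$. Since $g\geq 2$, the theorems of Riemann--Roch and Clifford give
\begin{equation}\label{eq:clifford}
 \ell(N)\le3\quad\text{whenever }\deg N=4 .
\end{equation}
We orient $B$ as the boundary of $R$, and regard differentials on $B$ as measures. By Walsh's theorem, the measures on $B$ which annihilate both $\RX$ and its complex conjugate are exactly the holomorphic differentials on $Y$.

A nonconstant function $\phi$ which is analytic on $X$ and unimodular on $B$ has strictly increasing argument on each $B_j$, and so has at least $g+1$ zeros. It extends to $Y$ with divisor $Z_\phi-JZ_\phi$, where $Z_\phi$ is its divisor of zeros in $R$. It is a \emph{minimal inner function} if $\deg Z_\phi=g+1$. It then maps each $B_j$ bijectively onto the unit circle. Two such functions are \emph{equivalent} if one is a disk automorphism composed with the other.

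Fix $z_0\in R$ and let $\Pi=B_0\times\dots\times B_g$. We need the following facts; see \cite{Gr}, \cite[\S2]{DM} and \cite[\S2]{Pi}. For each $p\in\Pi$ there is a unique minimal inner function $\phi_p$ which vanishes at $z_0$ and equals $1$ at $p_0,\dots,p_g$. It depends continuously on $p$ in the topology of locally uniform convergence. Every analytic $f$ on $R$ with $\re f>0$ and $f(z_0)=1$ is an average of the functions $(1+\phi_p)/(1-\phi_p)$. Taking Cayley transforms, we see that if $\sigma(T)\subset R$, then
\begin{equation}\label{eq:test}
 X\text{ is a spectral set for }T\iff\|\phi_p(T)\|\le1\text{ for all }p\in\Pi .
\end{equation}

\begin{lemma}\label{lem:nonspecial}
Let $p\in\Pi$ and let $\nu$ be a holomorphic differential on $Y$. If $\nu$ vanishes at every $p_j$, or if $\nu$ is real on $B$ and nonnegative at every $p_j$, then $\nu=0$. If $\phi$ is a minimal inner function and $N\ge0$, then $\ell(JZ_\phi+N)=2+\deg N$. In particular $L(JZ_\phi)=\spn\{1,\phi\}$.
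\end{lemma}

\begin{proof}
In the first case we may assume that $\nu$ is real on $B$. If $\nu\ne0$, it has an even number of zeros on each $B_j$, hence at least $2g+2$ in all, whereas its degree is $2g-2$. In the second case, the residue theorem for $\nu/(\phi_p-1)$ gives $\sum_j(\nu/d\arg\phi_p)(p_j)=0$, so $\nu$ vanishes at every $p_j$. Finally, $JZ_\phi$ is equivalent to the fiber of $\phi$ over $1$, which we have just shown to be nonspecial. Apply the Riemann--Roch theorem.
\end{proof}

\subsection{Positive differentials}
Let $E$ be a divisor of degree two supported in $R$, not necessarily effective. A pair $(\phi,\omega)$ \emph{belongs to} $E$ if $\phi$ is a minimal inner function and $\omega$ is a meromorphic differential on $Y$, positive on $B$, with
\[
 (\omega)=\wh Z_\phi-\wh E .
\]
For $E=2a$ this is the classical pair consisting of the Ahlfors function and Garabedian's dual extremal \cite{Ga}. We may replace $\phi$ by $(\phi-\lambda)/(1-\bar\lambda\phi)$, $|\lambda|<1$, provided that we multiply $\omega$ by $(\phi-\lambda)(\phi-\lambda)^\#$. So $\phi$ can always be taken to be nonzero on a given finite set.

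\begin{lemma}\label{lem:pair}
Some pair belongs to each such $E$.
\end{lemma}

\begin{proof}
Fix $p_0\in B_0$. For $t\in\mathbb R^g$ let $p_j\in B_j$ satisfy $\arg(p_j-z_j)=t_j$, and set
\[
 \omega_t=\prod_{e\in R}(z-e)^{-E(e)}\prod_{j=0}^g(z-p_j)^2\prod_{j=1}^g(z-z_j)^{-2}\,dz .
\]
For $j\ge1$, the factor $(z-p_j)^2(z-z_j)^{-2}dz$ has constant argument on $B_j$, equal to $t_j$ plus a fixed number. The remaining factor has no zero or pole in the closed disk bounded by $B_j$, and has an argument there which is continuous and periodic in $t$. The same reasoning applies on $B_0$, with the factor $(z-p_0)^2z^{-2}dz$ and the exterior disk, because $\deg E=2$. Thus $\omega_t$ has a real analytic argument $\vartheta_t$ on $B$ which differs from $\sum_{j\ge1}t_j1_{B_j}$ by a function continuous and periodic in $t$.

Since the period matrix of $R$ is invertible, we can write $\vartheta_t=\im F_t+\sum_{j\ge1}\lambda_j(t)1_{B_j}$ with $F_t$ analytic on $X$, and $\lambda(t)-t$ is continuous and bounded. By Brouwer's theorem $\lambda(t)=0$ for some $t$. Then $e^{-F_t}\omega_t$ is nonnegative on $B$, and reflects to a differential on $Y$ with divisor $2\sum p_j-\wh E$. Take $\phi=\phi_p$, and divide this differential by $(1-\phi)(1-\phi)^\#$, whose divisor is $2\sum p_j-\wh Z_\phi$.
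\end{proof}

\subsection{Symmetric domains}
The domain $R$ is symmetric if and only if $Y$ is hyperelliptic; see \cite[\S1]{Pi}. In that case $\zeta$ reflects to a function of degree two on $Y$ with $\zeta^\#=\zeta$. We write $h$ for its polar divisor, so that $Jh=h$. Every divisor $N$ of degree two with $\ell(N)\ge2$ is equivalent to $h$.

\begin{lemma}\label{lem:paired}
Let $R$ be symmetric. Points $b,c\in R$ are paired if and only if some meromorphic function with divisor $\wh b+\wh c-2h$ is positive on $B$.
\end{lemma}

\begin{proof}
By \eqref{eq:clifford}, $L(2h)=\spn\{1,\zeta,\zeta^2\}$. So the condition says that $\zeta(b),\zeta(c)$ are the roots of a real polynomial of degree at most two which is positive on $\Lambda$, a missing root being counted at $\infty$. This happens exactly when $b,c$ are paired.
\end{proof}

\begin{lemma}\label{lem:second}
Let $R$ be symmetric, $\phi$ a minimal inner function, and $q\in R$. There is a minimal inner function $\psi$ with $\psi(q)\ne0$ and $JZ_\psi+h\sim JZ_\phi+\wh q$.
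\end{lemma}

\begin{proof}
Let $N=\sum p_j+\wh q-h$, where $\sum p_j$ is the fiber of $\phi$ over $1$. Since $JN=N$ and $\deg N=g+1$, the space $L(N)$ contains two independent functions $s_1,s_2$ which are real on $B$. If $s$ is a nonzero real combination of them, then $(s)+N$ is effective and has odd degree on each $B_j$, so it is supported in $B$. Hence $s_1/s_2$ takes no value in $\mathbb R\cup\{\infty\}$ on $R$, and maps $R$ into a half plane. A Cayley transform $\psi$ of it is a nonconstant inner function of degree at most $g+1$. So the degree is exactly $g+1$, and the fibers of $\psi$ are equivalent to $N$. The Cayley transform can be chosen with $\psi(q)\neq0$.
\end{proof}

\section{A Family of Model Matrices}

\subsection{Cancellation}
We begin by showing that the integral in \eqref{eq:split} can be removed from any dilation of $T$.

\begin{lemma}\label{lem:cancel}
Let $T$ act on $H$, with $\sigma(T)\subset X$. Let $S$ act on a finite dimensional space $K$, with $\sigma(S)\subset R$, and let $\Gamma$ be a Hermitian form on $K$. Let $\omega$ be a measure on $B$ having a density bounded above and below by positive constants. Suppose that \eqref{eq:split} holds for linear maps $\xi\mapsto u_\xi\in L^2(B)$ and $\xi\mapsto k_\xi\in K$, the second of which is onto. Suppose also that $u_x=1-\phi$ and $k_x=0$ for some $x\in H$ and some minimal inner function $\phi$. Then $T$ dilates if and only if $(S,\Gamma)$ dilates.
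\end{lemma}

\begin{proof}
Sufficiency is immediate from \eqref{eq:split}. Suppose $T$ dilates, with measures $\mu_{\xi,\eta}$. Then
\[
 \nu_{\xi,\eta}=\mu_{\xi,\eta}-u_\xi\overline{u_\eta}\,\omega
\]
represents $f\mapsto\Gamma(f(S)k_\xi,k_\eta)$. Both $\nu_{\xi,x}$ and its conjugate $\nu_{x,\xi}$ annihilate $\RX$, so $\nu_{\xi,x}$ is a holomorphic differential. Let $p_0,\dots,p_g$ be the points at which $\phi=1$. As $\nu_{x,x}\ge-|1-\phi|^2\omega$, the differential $\nu_{x,x}$ is nonnegative at each $p_j$. It vanishes by Lemma~\ref{lem:nonspecial}.

Denote densities with respect to arc length by primes. The Cauchy--Schwarz inequality $|\mu'_{\xi,x}|^2\le\mu'_{\xi,\xi}\,\mu'_{x,x}$ now reads
\[
 \Bigl|u_\xi+\frac{\nu'_{\xi,x}}{(1-\bar\phi)\,\omega'}\Bigr|^2\omega'\le\mu'_{\xi,\xi}\quad\text{almost everywhere.}
\]
Thus $\nu'_{\xi,x}/(1-\bar\phi)$ is square integrable, and $\nu_{\xi,x}$ vanishes at each $p_j$. By Lemma~\ref{lem:nonspecial} again, $\nu_{\xi,x}=0$. The displayed inequality then gives $\nu_{\xi,\xi}\ge0$. Restricting $\nu$ to a subspace of $H$ which is mapped bijectively onto $K$ shows that $(S,\Gamma)$ dilates.
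\end{proof}

\subsection{The construction}\label{sub:model}
For an effective divisor $D$ in $R$, write $u|_D$ for the jet along $D$ of a function analytic near $D$. Let $C_D$ be multiplication by $z$ on the space of these jets. It is the cyclic matrix whose eigenvalues, with multiplicity, are given by $D$.

Suppose $\deg D=r+2$ with $r\ge0$. Choose distinct points $q_1,\dots,q_r\in R$ off $D$, and put $\bq=q_1+\dots+q_r$. Choose a pair $(\phi,\omega)$ belonging to $D-\bq$, with $\phi$ nonzero on $D+\bq$. Let
\[
 \cL=L(JZ_\phi+\wh\bq),\qquad\|u\|^2=\int_B|u|^2\omega .
\]
For $u\in\cL$ let $\alpha_i(u)$ be the residue of $u\,dz$ at $q_i$. Let $\beta_i(u)$ be the coefficient of the simple pole of $u$ at $Jq_i$, scaled so that
\[
 2\pi i\res_{q_i}(uv^\#\omega)=-\alpha_i(u)\overline{\beta_i(v)},\qquad u,v\in\cL .
\]
This is possible since $\omega$ has a simple zero at $q_i$. By Lemma~\ref{lem:nonspecial}, $\dim\cL=2r+2$ and the map $(\alpha,\beta):\cL\to\C^{2r}$ has kernel $\spn\{1,\phi\}$, so it is onto. Put
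\[
 [u,v]=2\pi i\sum_{a\in D}\res_a(uv^\#\omega).
\]
This depends on $u$ only through $u|_D$. The poles of $uv^\#\omega$ in $R$ lie in $D+\bq$, so for $f$ analytic on $X$,
\begin{equation}\label{eq:residue}
 \int_Bfu\bar v\,\omega=[fu,v]-\sum_if(q_i)\,\alpha_i(u)\overline{\beta_i(v)},\qquad u,v\in\cL .
\end{equation}

Next let $A'$ be a matrix with spectrum in $R$, acting on a space $K'$ which may be zero. Put
\[
 K=\C^r\oplus K',\qquad S=\operatorname{diag}(q_1,\dots,q_r)\oplus A',
\]
and write $k=\sum k_ie_i+k'$ for $k\in K$. For a Hermitian form $\Gamma$ on $K$ define
\begin{gather*}
 H_\Gamma=\{(u,k)\in\cL\times K:\ \alpha_i(u)=k_i,\ \beta_i(u)=\Gamma(k,e_i)\text{ for all }i\},\\
 \ip{(u,k)}{(v,l)}=\int_Bu\bar v\,\omega+\Gamma(k,l).
\end{gather*}
The projection of $H_\Gamma$ to $K$ is onto, and its kernel is spanned by $(1,0)$ and $(\phi,0)$. For $(u,k),(v,l)\in H_\Gamma$, equation \eqref{eq:residue} gives
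\begin{equation}\label{eq:glue}
 \int_Bfu\bar v\,\omega+\Gamma(f(S)k,l)=[fu,v]+\Gamma(f(A')k',l).
\end{equation}

Assume that the form on $H_\Gamma$ is positive definite, as it is whenever $\Gamma$ is. By \eqref{eq:glue} with $f=1$, the map
\[
 \rho(u,k)=u|_D\oplus k'
\]
is injective, and so by counting dimensions it is bijective. Define
\[
 T_\Gamma=\rho^{-1}(C_D\oplus A')\rho .
\]
The right side of \eqref{eq:glue} depends on $f$ and $(u,k)$ only through $f(C_D\oplus A')\rho(u,k)$. It therefore equals $\ip{f(T_\Gamma)(u,k)}{(v,l)}$, and so $T_\Gamma$ satisfies \eqref{eq:split}. Lemma~\ref{lem:cancel} applies with $x=(1-\phi,0)$, and gives
\begin{equation}\label{eq:iff}
 T_\Gamma\text{ dilates}\iff(S,\Gamma)\text{ dilates.}
\end{equation}

\subsection{Scalar inequalities}
For a minimal inner function $\psi$ and an operator $T$ put
\[
 d_T(\psi;\xi,\eta)=\|\xi\|^2+\|\eta\|^2-2\re\ip{\psi(T)\xi}{\eta}.
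\]
This is nonnegative for all $\xi,\eta$ exactly when $\|\psi(T)\|\le1$. In that case it vanishes exactly when $\eta=\psi(T)\xi$ and $\|\eta\|=\|\xi\|$. Define $d_{S,\Gamma}$ in the same way, with $\Gamma$ as the form. By \eqref{eq:split},
\begin{equation}\label{eq:defect}
 d_{T_\Gamma}\bigl(\psi;(u,k),(v,l)\bigr)=\|\psi u-v\|^2+d_{S,\Gamma}(\psi;k,l).
\end{equation}

\begin{lemma}\label{lem:rigid}
Suppose $r\le1$, $K'=0$, and $\Gamma$ is positive definite. Then $T_\Gamma$ dilates, and $\|\psi(T_\Gamma)\|<1$ for every minimal inner $\psi$ not equivalent to $\phi$. The vectors whose norm is preserved by $\phi(T_\Gamma)$ are the multiples of $\xi_0=(1,0)$, and $\ip{f(T_\Gamma)\xi_0}{\xi_0}=\int_Bf\omega$.
\end{lemma}

\begin{proof}
Here $S$ is absent or is a scalar in $R$. So $(S,\Gamma)$ dilates, by means of harmonic measure, and $d_{S,\Gamma}(\psi;k,l)>0$ unless $k=l=0$. Hence \eqref{eq:defect} vanishes exactly when $k=l=0$ and $\psi u=v$, and then $u,v\in\spn\{1,\phi\}$. If $u\ne0$, this makes $\psi$ equivalent to $\phi$. If $\psi=\phi$, it says that $u$ is constant. The last formula is a case of \eqref{eq:split}.
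\end{proof}

\begin{lemma}\label{lem:stable}
Fix a norm $|\cdot|$ on $K$. Suppose that $(S,\Gamma_0)$ dilates, that the form on $H_{\Gamma_0}$ is positive definite, and that for some $\epsilon>0$
\begin{equation}\label{eq:coercive}
 d_{T_{\Gamma_0}}\bigl(\phi_p;(u,k),(v,l)\bigr)\ge\epsilon\,(|k|^2+|l|^2)
\end{equation}
for all $p\in\Pi$ and $(u,k),(v,l)\in H_{\Gamma_0}$. Then for every Hermitian $\Gamma$ near $\Gamma_0$, the matrix $T_\Gamma$ is defined and has $X$ as a spectral set.
\end{lemma}

\begin{proof}
Let $\delta\le1$ be the norm of $\Gamma-\Gamma_0$. A fixed right inverse of $(\alpha,\beta)$ gives a linear bijection $(u,k)\mapsto(u_0,k)$ of $H_\Gamma$ onto $H_{\Gamma_0}$ with $\|u-u_0\|\le C\delta|k|$. So the form on $H_\Gamma$ is positive definite for small $\delta$. Since $d_{S,\Gamma_0}\ge0$, equation \eqref{eq:defect} gives
\[
 d_{T_\Gamma}\bigl(\phi_p;(u,k),(v,l)\bigr)\ge\tfrac12\,d_{T_{\Gamma_0}}\bigl(\phi_p;(u_0,k),(v_0,l)\bigr)-C'\delta\,(|k|^2+|l|^2),
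\]
with $C'$ independent of $p$. Now use \eqref{eq:coercive} and \eqref{eq:test}.
\end{proof}

\section{The Four Obstructions}

\begin{proposition}\label{prop:four}
Each of the following matrices is obstructed.
\begin{enumerate}
\item[(a)] $C_D$, where $\deg D=4$.
\item[(b)] $C_D\oplus a$, where $R$ is symmetric, $D=a+b+c$, and $b,c$ are not paired.
\item[(c)] $C_D\oplus C_{D'}$, where $R$ is symmetric, $\deg D'=2$, and $D=D'+b$ with $b\in R$.
\item[(d)] $C_D$, where $R$ is not symmetric and $\deg D=3$.
\end{enumerate}
\end{proposition}

The points of the divisors need not be distinct. The first three cases are treated together.

\begin{proof}[Proof of (a), (b) and (c)]
Put $D'=0$ in case (a) and $D'=a$ in case (b), and in both of these put $E_0=D'$. In case (c) choose $c\in R$ off $D$ and not paired with $b$, and put $E_0=D'-c$. Thus $D-E_0=b+c$ in cases (b) and (c).

We use the construction of Section~\ref{sub:model} with $A'=C_{D'}$. So $r=2$ in case (a), and $r=1$ otherwise. Choose the $q_i$, different from $c$ in case (c), so that
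\begin{equation}\label{eq:generic}
 2\wh\bq\not\sim\wh D-\wh E_0 .
\end{equation}
This can be done because the class of $2\wh q_1$ is not locally constant in $q_1$. Indeed, for a holomorphic differential $\nu$ which is real on $B$, the Abel sum of $\wh q_1$ is $2\re\int^{q_1}\nu$.

The matrix $S$ is similar to $C_{\bq+D'}$. Apply Lemma~\ref{lem:rigid} to the divisor $\bq+D'$, with $c$ as the auxiliary point in case (c). We obtain a pair $(\psi,\omega_1)$ belonging to $\bq+E_0$, with $\psi(q_i)\ne0$, an inner product $\Gamma_1$ on $K$, and a vector $k^0\in K$, with the following properties. The pair $(S,\Gamma_1)$ dilates. Every minimal inner function not equivalent to $\psi$ takes $S$ to a strict contraction. The vectors whose norm is preserved by $\psi(S)$ are the multiples of $k^0$. Lastly, $\Gamma_1(f(S)k^0,k^0)=\int_Bf\omega_1$. Taking $f$ equal to $1$ at $q_i$ and vanishing on the rest of $\bq+D'$, we find
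\begin{equation}\label{eq:nonzero}
 k_i^0\,\Gamma_1(e_i,k^0)=2\pi i\res_{q_i}\omega_1\ne0 .
\end{equation}
Note that $\psi$ is not equivalent to $\phi$, since $\wh Z_\psi-\wh Z_\phi\sim2\wh\bq+\wh E_0-\wh D\not\sim0$ by \eqref{eq:generic}.

Let $t\in(\C\setminus\{0\})^r$ act on $K$ by multiplying $e_i$ by $t_i$ and fixing $K'$. This commutes with $S$. So the inner product $\Gamma_t(k,l)=\Gamma_1(tk,tl)$ has the same properties as $\Gamma_1$, with $t^{-1}k^0$ in place of $k^0$. We claim that
\begin{equation}\label{eq:strict}
 \|\psi(T_{\Gamma_t})\|<1\quad\text{for some }t .
\end{equation}

Suppose not. Then for every $t$ the expression \eqref{eq:defect}, with $\Gamma=\Gamma_t$, vanishes for some nonzero $(u,k)$ and $(v,l)$. Thus $v=\psi u$, $l=\psi(S)k$, and $k$ is a multiple of $t^{-1}k^0$. If $k=0$, then $u$ and $\psi u$ are nonzero elements of $\spn\{1,\phi\}$, and $\psi$ is equivalent to $\phi$. So we may take $k=t^{-1}k^0$. The function $u$ lies in
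\[
 U=\{u\in\cL:\psi u\in\cL\}=L(N),\qquad N=JZ_\phi+\wh\bq-JZ_\psi,
\]
and it satisfies
\[
 \alpha_i(u)=k_i^0/t_i,\qquad\beta_i(u)=\bar t_i\,\Gamma_1(k^0,e_i).
\]
The $2r$ functions $1/t_i$ and $\bar t_i$ are linearly independent. In view of \eqref{eq:nonzero}, the vectors $(\alpha(u),\beta(u))$ so obtained span $\C^{2r}$. Hence $\ell(N)\ge2r=\deg N$.

In case (a) this contradicts \eqref{eq:clifford}. In the other two cases it gives $N\sim h$, so there is a function $s$ with $(s)=h-N$. The function $\omega_1/(ss^\#\omega)$ is positive on $B$, and its divisor is
\[
 \wh D-\wh E_0-2h=\wh b+\wh c-2h .
\]
By Lemma~\ref{lem:paired} the points $b,c$ are paired, contrary to assumption. This proves \eqref{eq:strict}.

Fix $t$ as in \eqref{eq:strict}, let $\Gamma_0=\Gamma_t$, and norm $K$ by $\Gamma_0$. If $\phi_p$ is equivalent to $\psi$, then $\|\phi_p(T_{\Gamma_0})\|<1$. If it is not, then $\|\phi_p(S)\|<1$. Since $\Pi$ is compact, the smaller of these two norms is at most $1-\epsilon$ for some $\epsilon>0$ and all $p$. As $\|(u,k)\|\ge|k|$ and $d_{T_{\Gamma_0}}\ge d_{S,\Gamma_0}$, the inequality \eqref{eq:coercive} follows.

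The vectors $k=t^{-1}k^0$ and $\psi(S)k$ have the same norm. They are independent, because $\psi(S)$ has spectral radius less than one. So there are inner products $\Gamma$ arbitrarily near $\Gamma_0$ with $\Gamma(\psi(S)k)>\Gamma(k)$, and for these $(S,\Gamma)$ does not dilate. By Lemma~\ref{lem:stable} and \eqref{eq:iff}, some such $T_\Gamma$ is a counterexample. It is similar to $C_D\oplus C_{D'}$.
\end{proof}

\begin{proof}[Proof of (d)]
Take $r=1$, $K'=0$ and $\Gamma_0=0$, and write $q=q_1$. Then $H_{\Gamma_0}$ is identified with the subspace $\cL_0=L(JZ_\phi+q)$ of $L^2(\omega)$. It has a basis $1,\phi,w$, where $w$ has a pole at $q$. It is enough to prove \eqref{eq:coercive}. For then a small negative $\Gamma$ gives a counterexample, by Lemma~\ref{lem:stable} and \eqref{eq:iff}.

We first show that, up to a factor, $1-|\phi|^2=0$ is the only Hermitian quadratic relation among $1,\phi,w$ on $B$. Such a relation has the form
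\[
 \kappa|w|^2+2\re(w\bar m)=\tau(\phi),
\]
where $\kappa$ is real, $m\in\spn\{1,\phi\}$, and $\tau$ is a real trigonometric polynomial of degree at most one. We must prove that $\kappa=0$ and $m=0$. We shall use the fact that $Y$ carries no nonconstant function of degree at most two.

Suppose $\kappa\ne0$. After completing the square, factoring the right side and rescaling $w$, we may assume that $|w|=|\phi-\lambda|$ on $B$, with $|\lambda|\le1$. Let $F$ be the fiber of $\phi$ over $\lambda$, and write $(w)=N-q-JZ_\phi$, where $N\geq0$ and $q\notin N$. Then $\wh N=\wh q+\wh F$. If $|\lambda|=1$, this forces $N=Jq+F$, and $w/(\phi-\lambda)$ has degree one. So $|\lambda|<1$, and
\[
 N=Jq+F_1+JF_2,\qquad F=F_1+F_2,\quad F_1,F_2\geq 0,\quad q\notin F_1 .
\]
The function $(\phi-\lambda)/w$ is inner, with zeros $q+F_2$. Therefore $\deg F_2\ge g$ and $\deg F_1\le1$. But then $(1-\bar\lambda\phi)/w$, whose divisor is $q+JF_1-Jq-F_1$, is nonconstant and has degree at most two. Hence $\kappa=0$.

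Suppose now that $m\ne0$. The identity $wm^\#+w^\#m=\tau(\phi)$ holds on $Y$, and $w$ is the only function in it with a pole at $q$. So $m^\#(q)=0$, and $m$ is a multiple of $1-\overline{\phi(q)}\phi$. The real linear map $m_1\mapsto2\re(m_1\bar m)$ on $\spn\{1,\phi\}$ has kernel $i\mathbb Rm$, so by counting dimensions its range contains $\tau(\phi)$. After subtracting some $m_1$ from $w$, we have $\re(w/m)=0$ on $B$. Since $w/m$ has just one pole in $X$, it has degree two by reflection. Hence $m=0$.

Now let $u,v\in\cL_0$ with $\|u\|^2+\|v\|^2=1$, and put $\delta=\|\phi_pu-v\|$. Then $|u|^2-|v|^2$ has norm at most $2\delta$ in $L^1(\omega)$. By what was just proved, the Hermitian tensor $u\otimes\bar u-v\otimes\bar v$ is within $C\delta$ of a multiple of $1\otimes1-\phi\otimes\bar\phi$, where $C$ does not depend on $p,u,v$. Applying $\bar\alpha$ in the second factor gives
\[
 \bigl\|\overline{\alpha(u)}\,u-\overline{\alpha(v)}\,v\bigr\|\le C'\delta .
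\]
By \eqref{eq:defect}, $\delta$ is a continuous function of $(p,u,v)$, which ranges over a compact set. Where $\delta$ vanishes, $u$ and $v=\phi_pu$ are independent. So the Gram determinant of $u,v$ is bounded away from zero when $\delta$ is small, and then $|\alpha(u)|+|\alpha(v)|\le C''\delta$. When $\delta$ is not small such a bound is trivial. This is \eqref{eq:coercive}.
\end{proof}

\section{Dilating the Exceptional Operators}

\subsection{Quadratic operators}
The case (E1) is known \cite{NT,BM}. We need the following form of it, which names the one function that has to be tested.

\begin{lemma}\label{lem:quadratic}
Let $(\psi,\omega)$ belong to $a+b$, where $a,b\in R$. If $(T-a)(T-b)=0$ and $\|\psi(T)\|\le1$, then $T$ dilates.
\end{lemma}

\begin{proof}
We may assume that $\psi(a)\psi(b)\ne0$. Lemma~\ref{lem:rigid}, with $r=0$, gives a $2\times2$ matrix $T_0$ which dilates and has $\|\psi(T_0)\|=1$. In suitable orthogonal decompositions,
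\[
 T=\begin{pmatrix}a&C\\0&b\end{pmatrix},\qquad T_0=\begin{pmatrix}a&c_0\\0&b\end{pmatrix},\quad c_0>0 .
\]
Let $\lambda$ be the divided difference of $\psi$ at $a,b$. The condition $\|\psi(T)\|\le1$ says that
\[
 |\lambda|^2\|C\|^2\le(1-|\psi(a)|^2)(1-|\psi(b)|^2),
\]
and for $T_0$ there is equality. So $C/c_0$ is a contraction, and hence a corner of a unitary. It follows that $f\mapsto f(T)$ is a compression of a multiple of $f\mapsto f(T_0)$.
\end{proof}

\subsection{The two symmetric cases}

\begin{proposition}\label{prop:positive}
An exceptional operator which has $X$ as a spectral set dilates.
\end{proposition}

\begin{proof}
Lemmas~\ref{lem:pair} and \ref{lem:quadratic} dispose of (E1), so let $R$ be symmetric. An operator $T$ of type (E3) is the orthogonal sum of a scalar and its restriction to the span of the ranges of $T-a$ and $(T-a)^*$. So we need only treat $n\times n$ matrices with $n=3$ or $4$, and we do so in that order. Suppose that such a matrix $T$ is a counterexample.

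\smallskip\noindent\emph{Step 1: making the eigenvalues distinct.}
Since $T$ is similar to matrices arbitrarily near a diagonal one, there is an inner product in which $\max_p\|\phi_p(T)\|<1$. Adding a small multiple of it to the given inner product, we get a counterexample with the same strict inequality. By \eqref{eq:test} and Arveson's theorem, all nearby matrices are then counterexamples.

If $n=4$, write $T=a+VW$, where $V$ is an injective $4\times2$ matrix. By changing $W$ we can perturb the $2\times2$ matrix $a+WV$ at will, and so make its eigenvalues distinct, different from $a$, and still paired. We may thus assume that $T$ is similar to
\[
 A=\operatorname{diag}(a,b,c)\quad\text{or}\quad A=\operatorname{diag}(a,b,c,a),
\]
where $a,b,c$ are distinct, and $b,c$ are paired if $n=4$. Put $D=a+b+c$.

\smallskip\noindent\emph{Step 2: an extremal form.}
Let $\mathcal K$ be the closed convex cone of Hermitian forms $G$ on $\C^n$ such that $G(\phi_p(A)\xi)\le G(\xi)$ for all $p$ and $\xi$. Iterating this inequality shows that $G\ge0$. The Euclidean form is an interior point of $\mathcal K$. By \eqref{eq:test} and a limit argument, $G(f(A)\xi)\le\|f\|^2G(\xi)$ for all $G\in\mathcal K$ and all $f$ analytic on $X$.

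Let $\mathcal D\subset\mathcal K$ be the closed convex cone of those $G$ for which $(A,G)$ dilates. We are assuming that $\mathcal D\ne\mathcal K$. Since $\mathcal K$ is the convex hull of its boundary, $\partial\mathcal K\setminus\mathcal D$ is a nonempty open subset of $\partial\mathcal K$. It has dimension $n^2-1$.

Let $G\in\partial\mathcal K\setminus\mathcal D$. Its null space is invariant for $A$. If this were nonzero, the quotient would be a counterexample of size less than $n$, and those have already been excluded. So $G$ is positive definite. Being a boundary point, it admits $\phi=\phi_p$ and vectors $x$ and $y=\phi(A)x$ with $G(x)=G(y)=1$. These two vectors are independent. By rotating $\phi$ we may take $p_0$ to be a point fixed in advance.

The functional $f\mapsto G(f(A)x,y)$ has norm one and takes the value $1$ at $\phi$. Represent it by a measure $\nu$ of norm one on $B$. Then $\omega=\phi\nu$ is a probability measure, and
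\begin{equation}\label{eq:active}
 G(f(A)x,y)=\int_Bf\bar\phi\,\omega,\qquad G(\xi,x)=G(\phi(A)\xi,y)
\end{equation}
for all $f$ and $\xi$. The second identity holds because $\phi(A)$ is a contraction which preserves the norm of $x$. By the F. and M. Riesz theorem, $\nu$ is a meromorphic differential on $R$, of class $H^1$ near $B$, with at most simple poles at $a,b,c$ and no others. So $\omega$ reflects to a differential on $Y$. Its divisor is invariant under $J$, is at least $\wh Z_\phi-\wh D$, and is even on $B$. Comparing degrees,
\begin{equation}\label{eq:q}
 (\omega)=\wh Z_\phi-\wh D+\wh q\quad\text{for some }q\in X .
\end{equation}

\smallskip\noindent\emph{Step 3: general position.}
Let $\Sigma$ consist of $a,b,c$ and the points of $X$ at which $\zeta$ is real or infinite. It is one dimensional and contains $B$. We show that $G$ can be chosen with $q\notin\Sigma$, by bounding the dimension of the set of forms which satisfy \eqref{eq:active} and \eqref{eq:q} with $q\in\Sigma$. Since $Y$ is a real algebraic curve and $\phi,\omega$ have bounded degree, the sets involved are semialgebraic, and real dimensions may be counted fiber by fiber.

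Given $q$, equation \eqref{eq:q} fixes the class of $2\sum p_j\sim\wh Z_\phi$, and leaves finitely many classes for $\sum p_j$. Each class determines $p$, by Lemma~\ref{lem:nonspecial} and the normalization of $p_0$. Then $\omega$ is determined by its divisor and its mass. So $(q,\phi,\omega)$ contributes at most one parameter.

Let $d\in\{2,3\}$ be the dimension of the cyclic subspace generated by $x$. Then $x$ lies in a finite union of subspaces of complex dimension at most $n-3+d$. Up to a unimodular factor, which does not affect \eqref{eq:active}, it contributes at most $2(n-3+d)-1$ parameters. The first identity in \eqref{eq:active} leaves $2(n-d)$ parameters for $G(\cdot,y)$, and the second then determines $G(\cdot,x)$. The rest of $G$ contributes $(n-2)^2$. The total is
\[
 1+\bigl(2(n-3+d)-1\bigr)+2(n-d)+(n-2)^2=n^2-2 .
\]
So we can fix $G\in\partial\mathcal K\setminus\mathcal D$ with $q\notin\Sigma$. The pair $(\phi,\omega)$ then belongs to $D-q$. For $|\lambda|<1$, both \eqref{eq:active} and \eqref{eq:q} persist when $\phi,x,y,\omega$ are replaced by
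\[
 \frac{\phi-\lambda}{1-\bar\lambda\phi},\qquad x-\bar\lambda y,\qquad y-\lambda x,\qquad|\phi-\lambda|^2\omega .
\]
Hence we may also assume that $\phi$ is nonzero on $D+q$.

\smallskip\noindent\emph{Step 4: a formula for $G$.}
Since $\omega/\phi$ has a pole at each of $a,b,c$, the component of $x$ in each eigenspace of $A$ has nonzero inner product with $y$. If $n=3$, let $K'=0$. If $n=4$, let $K'$ be the line in the eigenspace of $a$ which is $G$-orthogonal to $y$, and let $A'=a$. Identify $A$ with $C_D\oplus A'$ in such a way that $x=1|_D\oplus0$, and use the notation of Section~\ref{sub:model} with $r=1$. Then \eqref{eq:active} becomes
\begin{equation}\label{eq:rows}
 G(u|_D\oplus k',y)=[u,\phi],\qquad G(u|_D\oplus k',x)=[u,1].
\end{equation}

As $\dim\cL=4$, there is a nonzero $u_*\in\cL$ with $u_*|_D=0$. For any such function, \eqref{eq:residue} gives $\int_Bu_*\bar v\,\omega=-\alpha(u_*)\overline{\beta(v)}$ for all $v\in\cL$. Taking $v=u_*$, we see that we can normalize so that
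\[
 \alpha(u_*)=1,\qquad\beta(u_*)=-\gamma,\qquad\gamma=\|u_*\|^2>0 .
\]
It also follows that $u_*$ is orthogonal to $\cL_0=\ker\beta$, and that $u\mapsto u|_D$ is bijective on $\cL_0$. Define $G_0(u|_D\oplus k')=\|u\|^2$ for $u\in\cL_0$. By \eqref{eq:residue}, the measures $u\bar v\,\omega$ show that $G_0\in\mathcal D$, and $G_0$ too satisfies \eqref{eq:rows}. So $x$ and $y$ are in the kernel of $G-G_0$, and there is a Hermitian form $Q$ on $K$ with
\[
 G(u|_D\oplus k')=\|u\|^2+Q(\alpha(u)e_1+k'),\qquad u\in\cL_0 .
\]
A general $u\in\cL$ is the sum of an element of $\cL_0$ and $s(u)u_*$, where $s(u)=-\beta(u)/\gamma$. Hence, for $u\in\cL$ and $k\in K$ with $k_1=\alpha(u)$,
\begin{equation}\label{eq:G}
 G(u|_D\oplus k')=\|u\|^2+Q(k-s(u)e_1)-\gamma|s(u)|^2 .
\end{equation}

\smallskip\noindent\emph{Step 5: testing with a second inner function.}
Take $\psi$ from Lemma~\ref{lem:second}, put $w=\psi(q)$, and let $v_0$ be a function with
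\[
 (v_0)=h+JZ_\psi-JZ_\phi-\wh q .
\]
Both $U=\spn\{v_0,\zeta v_0\}$ and $\psi U$ lie in $\cL$. Since $q\notin\Sigma$, the function $v_0$ has simple poles at $q$ and $Jq$, and $\zeta(q)\ne\zeta(Jq)$. Therefore $u\mapsto(\alpha(u),s(u))$ maps $U$ onto $\C^2$. For $u\in U$ we have
\[
 \|\psi u\|=\|u\|,\qquad\alpha(\psi u)=w\,\alpha(u),\qquad s(\psi u)=s(u)/\bar w .
\]
By \eqref{eq:G}, the inequality $G(\xi)\ge G(\psi(A)\xi)$ thus gives
\begin{equation}\label{eq:Q}
 Q(k-se_1)-\gamma|s|^2\ge Q\bigl(\psi(S)k-(s/\bar w)e_1\bigr)-\gamma|s/\bar w|^2,\qquad k\in K,\ s\in\C .
\end{equation}
Setting $k=0$ and using $|w|<1$, we get $Q(e_1)\le\gamma$. Replace $G$ by $(1-\epsilon)G+\epsilon G_0$, which is positive definite and lies in $\mathcal K\setminus\mathcal D$ for small $\epsilon>0$. This multiplies $Q$ by $1-\epsilon$. So we may assume that \eqref{eq:G} and \eqref{eq:Q} hold with $Q(e_1)<\gamma$. Then
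\[
 \Gamma(k)=\max_{s\in\C}\bigl\{Q(k-se_1)-\gamma|s|^2\bigr\}
\]
defines a Hermitian form on $K$. Maximizing both sides of \eqref{eq:Q} gives $\Gamma(k)\ge\Gamma(\psi(S)k)$. In particular $\Gamma\ge0$.

It follows that $(S,\Gamma)$ dilates. For $n=3$ this is clear, since $S$ is a scalar. For $n=4$, multiply $v_0v_0^\#\omega$ by the function provided by Lemma~\ref{lem:paired}. The product is positive on $B$ and has divisor $\wh Z_\psi-\wh q-\wh a$, so with $\psi$ it forms a pair belonging to $q+a$. Apply Lemma~\ref{lem:quadratic} to $S=\operatorname{diag}(q,a)$ and the sum of $\Gamma$ and a small multiple of the Euclidean form, and pass to the limit.

Finally, the maximum defining $\Gamma(k)$ is attained at the number $s_k$ given by $Q(k-s_ke_1,e_1)=-\gamma s_k$, and $\Gamma(k,l)=Q(k-s_ke_1,l)$. So $\Gamma(k,e_1)=-\gamma s_k$, and
\[
 H_\Gamma=\{(u,k):\alpha(u)=k_1,\ s(u)=s_k\}.
\]
By \eqref{eq:G}, $G(\rho(u,k))=\|u\|^2+\Gamma(k)$ on $H_\Gamma$. An element of the kernel of $\rho$ has the form $(tu_*,te_1)$ with $s_{te_1}=t$, which forces $t=0$. So $\rho$ is a unitary equivalence between $T_\Gamma$ and $(A,G)$. By \eqref{eq:iff}, $G\in\mathcal D$. This is a contradiction.
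\end{proof}

\section{From Matrices to Operators}

\subsection{Algebraic operators}

\begin{lemma}\label{lem:algebraic}
Suppose that $A$ is algebraic, has spectrum in $R$, and has $X$ as a spectral set. If $A$ is not exceptional, then it is obstructed.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:intertwine} it suffices to find an invariant subspace on which $A$ is similar to one of the matrices in Proposition~\ref{prop:four}. Let $D$ be the divisor of the minimal polynomial, so that $\deg D\ge3$. The space is an algebraic direct sum of Jordan blocks \cite{Ka}. Hence it is the algebraic direct sum of invariant linear subspaces $W$ and $W'$, with $A|_W$ similar to $C_D$.

If $\deg D\ge4$, use (a) on a subspace of $W$. If $\deg D=3$ and $R$ is not symmetric, use (d). In the remaining case $W'\ne0$, because (E2) fails. If $A$ is not scalar on $W'$, then $W'$ has a cyclic invariant subspace of dimension two, and we use (c). If $A=a$ on $W'$, write $D=a+b+c$. Then $A-a$ has rank two, and the eigenvalues of $A$ on its range are $b,c$. These are not paired, because (E3) fails, and we use (b).
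\end{proof}

\subsection{Quotients of the Hardy space}
Let $H^2$ be the Hardy space of $R$. By a theorem of Voichick \cite{Vo}, a nonzero closed subspace invariant under $\RX$ has the form $\theta H^2$, where $\theta$ is bounded and analytic and $|\theta|$ is almost everywhere constant on each $B_j$.

\begin{lemma}\label{lem:hardy}
Let $\mathcal N\subset H^2$ be a closed $\RX$-invariant subspace of infinite codimension. Then multiplication by $z$ on $H^2/\mathcal N$ is obstructed.
\end{lemma}

\begin{proof}
If $\mathcal N=0$, evaluate at four points and apply Lemma~\ref{lem:intertwine} and Proposition~\ref{prop:four}(a). So let $\mathcal N=\theta H^2$. We note that
\begin{equation}\label{eq:nomultiple}
 \theta H^1\text{ contains no nonzero function which is analytic on }X .
\end{equation}
Indeed, such a function $F$ would lie in $\theta H^\infty$, and the closure of $FH^2$ has finite codimension.

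There is a function $\theta_0$, analytic on $X$, such that $\Theta=\theta\theta_0$ is unimodular almost everywhere on $B$. To see this, recall that the periods of the conjugate of the Green's function with pole $z$ are, up to sign, $2\pi$ times the harmonic measures of $B_1,\dots,B_g$ at $z$. These harmonic measures are linearly independent modulo constants. So the sums of $g$ period vectors form a set with interior, and finite sums cover $\mathbb R^g/2\pi\mathbb Z^g$. We may therefore take $\log|\theta_0|$ to be the harmonic function with boundary values $-\log|\theta|$, minus a suitable finite sum of Green's functions. Let $Z_0$ be the zero divisor of $\theta_0$.

Apply Frostman's theorem \cite{Gar} on the universal cover of $R$. It gives a noncritical value $\lambda$ in the unit disk for which $-\log|(\Theta-\lambda)/(1-\bar\lambda\Theta)|$ is the sum of the Green's functions at the zeros of $\Theta-\lambda$. There are infinitely many zeros, since otherwise $\Theta$ would be analytic on $X$, contrary to \eqref{eq:nomultiple}. Let $q_1,\dots,q_4$ be four of them, and let $Z_1$ be the sum of $\deg Z_0+2$ others. Take $(\phi,\omega_0)$ belonging to $Z_1-Z_0$, and put $\omega=|\Theta-\lambda|^2\omega_0$. On $B$,
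\begin{equation}\label{eq:holo}
 \theta\bar\phi\,\omega=(1-\bar\lambda\Theta)\,\frac{(\Theta-\lambda)\,\omega_0}{\theta_0\,\phi}.
\end{equation}
The right side is a bounded holomorphic differential on $R$ which vanishes at $q_1,\dots,q_4$.

By Proposition~\ref{prop:four}(a) there is an inner product $\Gamma$ on $\C^4$ which makes $S=\operatorname{diag}(q_1,\dots,q_4)$ a counterexample. Let $\mathcal M=\prod(z-q_i)^{-1}H^2$. For $u\in\mathcal M$ let $\alpha(u)\in\C^4$ be the vector of residues, and give $\mathcal M$ the equivalent inner product
\[
 \int_Bu\bar v\,\omega+\Gamma(\alpha(u),\alpha(v)).
\]
Let $T$ be the compression of multiplication by $z$ to $H=\mathcal M\ominus\theta\mathcal M$. Then $T$ is similar to the operator in the statement. It satisfies \eqref{eq:split} with $u_\xi=\xi$ and $k_\xi=\alpha(\xi)$, and so it has $X$ as a spectral set. By \eqref{eq:holo} and Cauchy's theorem, $1$ and $\phi$ belong to $H$. Lemma~\ref{lem:cancel} will show that $T$ does not dilate, once we know that $\alpha(H)=\C^4$.

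Suppose $k$ is $\Gamma$-orthogonal to $\alpha(H)$, and let $v\in\mathcal M$ represent the functional $u\mapsto\Gamma(\alpha(u),k)$. Then $v\in\theta\mathcal M$, and $\int_Bu\bar v\,\omega=0$ for all $u\in H^2$. So $\bar v\,\omega=F\,dz$ with $F\in H^2$. The differential $vF\,dz=|v|^2\omega$ is of class $H^1$ near $B$ and real on $B$, and so it continues across $B$. Thus $vF\prod(z-q_i)$ is analytic on $X$ and lies in $\theta H^1$. By \eqref{eq:nomultiple} it vanishes. Hence $v=0$, and $k=0$.
\end{proof}

\subsection{Proof of the main theorem}
It remains to split off the singular part. The decomposition goes back to Sarason \cite{Sa} and Mlak \cite{Ml}, and we include the short argument. By a \emph{thin set} we mean a closed subset $\Delta$ of some $B_j$ of length zero. Polynomials are dense in $C(\Delta)$. By Fatou's theorem, applied in the disk on the sphere which is bounded by $B_j$ and contains $R$, some $f_\Delta$ in the closure of $\RX$ equals $1$ on $\Delta$ and has modulus less than one on $X\setminus\Delta$.

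\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume (2), so that $A=N\oplus A_1$ with $N$ singular and $A_1$ exceptional. Let $\mathsf E$ be the spectral measure of $N$. Suppose $T=VAV^{-1}$ has $X$ as a spectral set. For a thin set $\Delta$, the idempotent $V(\mathsf E(\Delta)\oplus0)V^{-1}$ is the strong limit of the contractions $f_\Delta^m(T)$, and so it is an orthogonal projection. Since $N$ is singular, the same follows for every Borel set $\Delta\subset B$ by taking finite sums and strong limits. Hence $T$ is the orthogonal sum of a normal operator with spectrum in $B$ and an operator similar to $A_1$. The latter is exceptional, so $T$ dilates by Proposition~\ref{prop:positive}.

Now assume (1), that is, that $A$ is not obstructed. Then $A$, acting on $H$, has a normal $B$-dilation $N$, with spectral measure $\mathsf E$. By Sarason's lemma \cite{Sa}, $H$ is the orthogonal difference of two subspaces invariant under $\{f(N):f\in\RX\}$. For a thin set $\Delta$, the operators $\mathsf E(\Delta)$, $N\mathsf E(\Delta)$ and $N^*\mathsf E(\Delta)$ all lie in the strong closure of this algebra, so they commute with $P_H$. It follows that $A=A_s\oplus A_1$, where $A_s$ is a singular normal operator and $A_1$ has a normal $B$-dilation with absolutely continuous spectral measure. By Lemma~\ref{lem:intertwine}, $A_1$ is not obstructed.

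Suppose $A_1$ is not algebraic. By Kaplansky's lemma \cite{Ka}, there is a vector $y$ for which the vectors $A_1^my$, $m\geq0$, are linearly independent. The dilation gives a nonnegative $w\in L^1(B)$ with
\[
 \|f(A_1)y\|^2\le\int_B|f|^2w\,|dz|,\qquad f\in\RX .
\]
Choose an outer function $F\in H^2$ such that $|F|^2/(1+w)$ is constant on each $B_j$. Then $F\,\RX$ is dense in $H^2$, and $Ff\mapsto f(A_1)y$ extends to a bounded operator on $H^2$ which intertwines the two actions of $\RX$. Its kernel $\mathcal N$ is invariant and has infinite codimension. The induced map on $H^2/\mathcal N$ is injective, so Lemmas~\ref{lem:hardy} and \ref{lem:intertwine} show that $A_1$ is obstructed. This is a contradiction.

Thus $A_1$ is algebraic. It has no eigenvalue $\lambda\in B$, because $f_{\{\lambda\}}^m(A_1)\to0$ strongly by absolute continuity. So $\sigma(A_1)\subset R$, and $A_1$ is exceptional by Lemma~\ref{lem:algebraic}.
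\end{proof}

\end{document}
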